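\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\def\la{\lambda}\def\si{\sigma}
\def\sH{\mathcal H}\def\sS{\mathcal S}\def\sZ{\mathcal Z}\def\sD{\mathcal D}
\def\sF{\mathcal F}\def\sL{\mathcal L}\def\sE{\mathcal E}\def\sK{\mathcal K}
\def\ba{\mathbf a}\def\bm{\mathbf m}\def\sx{\mathsf x}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}\def\ch{\operatorname{ch}}
\def\res{\operatorname{res}}\def\inv{\operatorname{inv}}\def\wt{\operatorname{wt}}
\def\hR{\widehat R}\def\hB{\widehat B}\def\tF{\widetilde{\mathcal F}}

\begin{document}
\title[Irreducible characters of $q$-Schur superalgebras]{Irreducible characters of $q$-Schur superalgebras over an arbitrary field}
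\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field and suppose that $q^2\in F^\times$ has finite quantum characteristic $l$. For all $m,n,r$, we determine the irreducible modules of the $q$-Schur superalgebra $\sS_F(m|n,r)$ together with their characters. The answer is a formula of Kazhdan--Lusztig type whose coefficients depend only on $l$ and on the characteristic of $F$. In characteristic $0$ they are given by an explicit combinatorial recursion.
\end{abstract}
\maketitle

\section{Introduction}

The irreducible modules of Schur superalgebras in odd characteristic were classified by Donkin \cite{D} for $m,n\ge r$ and by Brundan and Kujawa \cite{BK} in general. Du, Gu and Wang \cite{DGW} classified those of $\sS_F(m|n,r)$ when $F$ has characteristic $0$, $q$ is a root of unity of odd order and $m+n\ge r$. They treated positive characteristic in \cite{DGW2}. Du, Lin and Zhou \cite{DLZ} then found the highest weights for all $m,n,r$ in every characteristic other than $2$. These theorems label the irreducible modules but do not give their dimensions. For $q=1$, the weight multiplicities are the signed $p$-Kostka numbers, for which reduction theorems are known \cite{D,GLOW}.

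In this paper we determine the irreducible modules \emph{and their characters}, with no condition on $F$, on the parity of $l$, or on $m,n,r$. To each pair of partitions with $|\mu|+l|\eta|=r$ we attach a module with character
$$\sum_{(\bm,\eta')}(P^{-1})_{(\bm(\mu),\eta),(\bm,\eta')}(1)\;e_{\bm}(x|y)\,\chi_{\eta'}(y_1^l,\ldots,y_n^l),$$
and the nonzero ones are exactly the irreducible modules (Theorem \ref{main}). Here $e_\bm$ is a product of elementary supersymmetric functions, $\chi_{\eta'}$ is an irreducible character of $GL_n$, and $P$ is a unitriangular matrix of Laurent polynomials which is independent of $m$ and $n$. In characteristic $0$, $P$ is computed from a statistic on tableaux (Proposition \ref{recursion}). In characteristic $p$ it records the stalks of certain indecomposable complexes, as do the $p$-Kazhdan--Lusztig polynomials of \cite{JMW,RW}. The formula also gives all finite dimensional irreducible characters of the supergroup $GL(m|n)$ in odd characteristic and of its quantum analogue (Corollary \ref{supergroup}).

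The proof uses flags in representations of the cyclic quiver. The arrows act as zero on the even steps of a flag and are unrestricted on the odd steps. Representations which are not nilpotent therefore occur, and their monodromy accounts for the partition $\eta$. We classify the indecomposable summands of the resulting complexes with coefficients in $F$. We then show that $\sS_F(N|N,r)$, for $N\ge r$, is both a subalgebra and a quotient of the associated completed convolution algebra.

The general method is Ginzburg's \cite{CG}. For $n=0$ and characteristic $0$, the characters are due to Varagnolo and Vasserot \cite{VV}. Purely even flags give the quiver Schur algebras of Stroppel and Webster \cite{SW}, and purely odd flags those of Prze\'zdziecki \cite{P}. Their comparison with Hecke algebras through polynomial representations \cite{BKl,MS} is the model for \S\S6--7. Summands of the kind found in \S5 were described in characteristic $0$ by Lusztig \cite{L} for acyclic affine quivers and by Hennecart \cite[\S7]{H} for purely odd flags on the cyclic quiver. Yang \cite{Y} uses mixed flags on the nilpotent cone to realise the semisimple Schur superalgebra over $\mathbb Q$. Travkin and Yang \cite{TY} have recently developed a Kazhdan--Lusztig theory for quantum supergroups at roots of unity by way of the Gaiotto conjecture. We claim no priority for the existence of such a theory in characteristic $0$, and we have not compared their geometry with ours. To our knowledge, no formula of this kind was available in positive characteristic.

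The sections are as follows:
\begin{enumerate}
\item Introduction
\item Quantum Schur superalgebras
\item Standard characters
\item Mixed flags for the cyclic quiver
\item Indecomposable summands and the matrix $P$
\item A polynomial representation
\item The convolution algebra
\item Irreducible $\sS_F(m|n,r)$-modules and their characters
\end{enumerate}

Throughout, $\sZ=\mathbb Z[\upsilon^{\pm1}]$ and $t=\upsilon^2$. The field $F$ is a $\sZ$-algebra via $\upsilon\mapsto q$. Put $[i]=(t^i-1)/(t-1)\in\sZ$. We assume that $[i]=0$ in $F$ for some $i>0$, and let $l\ge2$ be the least such $i$. This includes the case $q=1$, $l=\operatorname{char}F$. Put $I=\mathbb Z/l\mathbb Z$; the elements $[i]\in F$, $i\in I$, are distinct. Varieties are complex, and sheaves and homology have coefficients in $F$. Weights are ordered lexicographically.

\section{Quantum Schur superalgebras}

Let $W=\mathfrak S_r$, and let $\sH$ be its Hecke algebra over $\sZ$, with $(T_j-t)(T_j+1)=0$. Let $\Lambda(m|n,r)$ be the set of compositions $\la=(\la^{(0)}|\la^{(1)})$ of $r$ with $m$ even and $n$ odd parts. Summing over $w_0w_1\in W_\la=W_{\la^{(0)}}\times W_{\la^{(1)}}$, put
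$$z_\la=\sum(-t)^{-\ell(w_1)}T_{w_0w_1},\qquad \pi_\la=\sum t^{\ell(w_0)-\ell(w_1)},$$
so that $z_\la^2=\pi_\la z_\la$. Define
$$\sS(m|n,r)=\End_\sH\Big(\bigoplus_\la z_\la\sH\Big),\qquad \sS_F(m|n,r)=\sS(m|n,r)\otimes_\sZ F.$$
Let $1_\la$ be the projection onto $z_\la\sH$. The character of a left module $L$ is $\ch L=\sum_\la\dim(1_\la L)\,x^{\la^{(0)}}y^{\la^{(1)}}$.

Let $\sD_{\la\mu}$ be the set of shortest $W_\la$-$W_\mu$ double coset representatives. Let $\sD^\circ_{\la\mu}$ consist of those $d$ for which $d^{-1}W_{\la^{(i)}}d\cap W_{\mu^{(1-i)}}=1$ for $i=0,1$. We use two known results.
\begin{itemize}
\item[(S1)] (\cite[5.8]{DR}) The maps $\phi^d_{\la\mu}:z_\mu h\mapsto\pi_\nu^{-1}z_\la T_dz_\mu h$, for $d\in\sD^\circ_{\la\mu}$, form a $\sZ$-basis of $\sS(m|n,r)$. Here $W_\nu=d^{-1}W_\la d\cap W_\mu$, with parities inherited from $\mu$. Moreover, $\phi^d_{\la\mu}(z_\mu)\in z_\la\sH\cap\sH z_\mu$.
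\item[(S2)] (\cite[Cor.~8.4]{DG}; see also \cite[\S3]{DLZ}) The $\sZ$-algebra $\sS(m|n,r)$ is generated by the $1_\la$ and the divided powers of the Chevalley generators. On each weight space these are multiples of some $\phi^1_{\la\mu}$. Hence the $\phi^1_{\la\mu}$ with $1\in\sD^\circ_{\la\mu}$ generate $\sS(m|n,r)$.
\end{itemize}
The element $\phi^d_{\la\mu}(z_\mu)$ is supported on $W_\la dW_\mu$ and involves $z_\la T_d$ with coefficient $1$. So $\sS_F(m|n,r)$ embeds in $\End_{\sH_F}(\bigoplus z_\la\sH_F)$. For $l\ge3$ the two are equal \cite[\S5]{DGW}. For $l=2$ the latter is $\sS_F(m+n|0,r)$, so our results cover both algebras.

Fix $N\ge m,n,r$, and write $\sS=\sS(N|N,r)$ and $\sS_F=\sS_F(N|N,r)$. Then $\sS_F(m|n,r)=e\sS_Fe$ for a sum $e$ of idempotents $1_\la$. \emph{Until \S8, all weights lie in $\Lambda(N|N,r)$.} We call $1,\ldots,N$ the \emph{even letters} and $N+1,\ldots,2N$ the \emph{odd letters}, and write
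$$j\prec k\iff j<k\ \text{ or }\ j=k>N.$$

The Jucys--Murphy elements are $J_1=0$ and $J_{j+1}=t^{-1}(T_jJ_jT_j+T_j)$. Their eigenvalues on $\sH_F$ are among the $[i]$ \cite[3.32]{M}. A $W_\la$-invariant polynomial $f$ defines an element $f^J\in1_\la\sS1_\la$ by $z_\la h\mapsto z_\la f(J_1,\ldots,J_r)h$.

\begin{lemma}\label{JM}
Let $L$ be an $\sS_F$-module with highest weight $\la=(\mu|\beta)$, where $\mu$ is a partition of $s$. Let $i_1,\ldots,i_s$ be the contents of the nodes of $\mu$, read along the rows. If $f$ is $W_\la$-invariant and involves only the first $s$ variables, then $f^J$ acts on $1_\la L$ as $f([i_1],\ldots,[i_s])$.
\end{lemma}
\begin{proof}
Work first in the Hecke algebra of $\mathfrak S_s$. The semistandard basis \cite[4.13]{M} of the endomorphism ring of the permutation module of $\mu$ consists of the identity and of maps which factor through the permutation modules of partitions $\mu'\rhd\mu$. By \cite[3.32]{M}, the coefficient of the identity in $f^J$ is $f([i_1],\ldots,[i_s])$. After tensoring with the odd part and inducing to $\sH$, the other terms factor through $1_{(\mu'|\beta)}$, which kills $L$.
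\end{proof}

\section{Standard characters}

A \emph{string} is a sequence of nodes $u_1,\ldots,u_k$ with residues $i,i-1,\ldots,i-k+1\in I$. The node $u_j$ has \emph{height} $j$. A \emph{multisegment} $\bm$ is a finite multiset of strings. Let $\xi_\bm$ be the operator on the span of its nodes given by $u_j\mapsto u_{j-1}$ and $u_1\mapsto0$. Order the nodes first by height, and then by a fixed order of the strings. For a partition $\mu$, let $\bm(\mu)$ be the multisegment formed by the columns of $\mu$, where the node $(a,b)$ has height $a$ and residue $b-a$.

A \emph{refined weight} is a sequence $\ba=(a_1,\ldots,a_{2N})$ of elements $a_j=(a_j^i)_{i\in I}\in\mathbb N^I$. Its weight is $|\ba|=(|a_1|,\ldots,|a_{2N}|)$. Let $\delta=(1,\ldots,1)\in\mathbb N^I$, and for $\beta\in\mathbb N^N$ let $\beta\delta=(0,\ldots,0,\beta_1\delta,\ldots,\beta_N\delta)$. Put
$$D(\ba)=\sum_{j<k}\sum_ia_j^ia_k^i+\sum_{j\prec k}\sum_ia_j^{i+1}a_k^i.$$

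A \emph{filling} of $\bm$ is a map $\tau$ from nodes to letters such that $\tau(\xi_\bm u)\prec\tau(u)$ whenever $\xi_\bm u\ne0$. Its refined weight $\ba(\tau)$ counts the nodes with each letter and residue. The height function is a filling, whose refined weight we denote by $\ba(\bm)$. Note that $\ba(\bm)$ determines $\bm$. Define
\begin{align*}
\inv\tau={}&\#\{(u',u): u'<u,\ \res u'=\res u,\ \tau(u')>\tau(u)\}\\
&-\#\{(u',u):\xi_\bm u\ne0,\ u'<\xi_\bm u,\ \res u'=\res\xi_\bm u,\ \tau(u')\not\prec\tau(u)\},\\
\deg\tau={}&D(\ba(\tau))-D(\ba(\bm))-2\inv\tau.
\end{align*}

We recall some facts about Young modules \cite{J}. The permutation $F\mathfrak S_k$-module $M^\beta$ is a direct sum of Young modules $Y^\eta$, $\eta\vdash k$, which are self-dual and absolutely indecomposable. The multiplicity $K_{\eta\beta}$ of $Y^\eta$ in $M^\beta$ vanishes unless $\beta\le\eta$, and $K_{\eta\eta}=1$. The polynomial $\chi_\eta=\sum_\beta K_{\eta\beta}y^\beta$ is the character of the irreducible $GL_N(\overline F)$-module with highest weight $\eta$. In characteristic $0$ it is the Schur function $s_\eta$.

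Let $\Sigma$ be the finite set of pairs $\si=(\bm,\eta)$, where $\eta$ is a partition and $\bm$ has $r-l|\eta|$ nodes. Put $\ba(\si)=\ba(\bm)+\eta\delta$ and $\wt\si=|\ba(\si)|$. Thus $\wt\si=(\mu|l\eta)$, where the lengths of the strings of $\bm$ are the column lengths of $\mu$. With formal symbols $\sx^\ba$, the \emph{standard character} of $\si$ is
\begin{equation}\label{standard}
A_\si=\sum_{\tau}\sum_{\beta}K_{\eta\beta}\,v^{\deg\tau}\,\sx^{\ba(\tau)+\beta\delta},
\end{equation}
where $\tau$ runs over the fillings of $\bm$.

\begin{lemma}\label{top}
The coefficient of $\sx^{\ba(\si)}$ in $A_\si$ is $1$, and every other $\sx^\ba$ which occurs has $|\ba|<\wt\si$.
\end{lemma}
\begin{proof}
The even letters increase strictly along each string. So the height function is the unique filling whose even weight is highest, and it has degree $0$. Now use the triangularity of $K_{\eta\beta}$.
\end{proof}

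Define $e_k(x|y)$ by $\sum_ke_k(x|y)u^k=\prod_i(1+x_iu)\prod_j(1-y_ju)^{-1}$. Let $e_\bm$ be the product of the $e_k$ over the lengths $k$ of the strings of $\bm$. If we put $v=1$ and replace $\sx^\ba$ by the monomial of weight $|\ba|$, then $A_\si$ becomes $e_\bm(x|y)\chi_\eta(y_1^l,\ldots,y_N^l)$.

\section{Mixed flags for the cyclic quiver}

Let $V$ be an $I$-graded complex vector space of dimension $\gamma\in\mathbb N^I$. Let $G=G_\gamma$ be its automorphism group, and let $E=E_\gamma$ be the space of endomorphisms of degree $+1$. For $\ba$ with $\sum a_j=\gamma$, let $\sF_\ba$ be the variety of graded flags $0=V_0\subseteq\cdots\subseteq V_{2N}=V$ with $\dim V_j/V_{j-1}=a_j$. Put
$$\tF_\ba=\{(\xi,V_\bullet)\in E\times\sF_\ba:\ \xi V_j\subseteq V_{j-1}\ (j\le N),\ \ \xi V_j\subseteq V_j\ (j>N)\}.$$
This is a vector bundle over $\sF_\ba$ of total dimension $D(\ba)$. The projection $p_\ba:\tF_\ba\to E$ is proper, so the complex $\sL_\ba=Rp_{\ba*}F[D(\ba)]$ is Verdier self-dual.

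Write $\sF_\ba^\bm=p_\ba^{-1}(\xi_\bm)$. The next argument adapts the paving of Hessenberg varieties in \cite{T}.

\begin{proposition}\label{paving}
The Poincar\'e polynomial of $\sF^\bm_\ba$ is $\sum v^{2\inv\tau}$, summed over the fillings of $\bm$ with $\ba(\tau)=\ba$. Its homology is spanned by classes of subvarieties.
\end{proposition}
\begin{proof}
Write $\xi=\xi_\bm$, and let $\Gamma\subseteq G$ be the unitriangular group for the ordered basis of nodes. Let $\mathfrak v\subseteq E$ be spanned by the matrix units $u\mapsto u'$ with $\xi u\ne0$ and $u'<\xi u$. The kernel of $\xi$ is spanned by an initial segment of the nodes, and $\xi$ is strictly increasing on the other nodes. Hence $\Gamma\cdot\xi\subseteq\xi+\mathfrak v$. Conversely, for $\xi'\in\xi+\mathfrak v$ define $g(\xi^ju)=\xi'^ju$, where $u$ is the highest node of a string. The same two properties show that $g\in\Gamma$ and $g\xi=\xi'g$. So the orbit map $\Gamma\to\xi+\mathfrak v$ is onto and has an algebraic section.

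The $\Gamma$-orbits on $\sF_\ba$ are those of the coordinate flags $V^\tau$, where $\tau$ is any map from nodes to letters of refined weight $\ba$. Let $\Gamma_\tau$ be the stabiliser of $V^\tau$. Let $\mathfrak h_\tau\subseteq E$ be spanned by the matrix units $u\mapsto u'$ with $\tau(u')\prec\tau(u)$. Then $gV^\tau\in\sF_\ba^\bm$ if and only if $g^{-1}\xi g\in\mathfrak h_\tau$. Therefore
$$(\Gamma V^\tau\cap\sF^\bm_\ba)\times\Gamma_\tau\cong\operatorname{Stab}_\Gamma(\xi)\times\big((\xi+\mathfrak v)\cap\mathfrak h_\tau\big).$$
The right side is empty unless $\xi\in\mathfrak h_\tau$, that is, unless $\tau$ is a filling. In that case it is an affine space. So $\Gamma V^\tau\cap\sF_\ba^\bm$ is irreducible and has the compactly supported cohomology of an affine space of dimension
$$\dim\Gamma/\Gamma_\tau-\dim\mathfrak v/(\mathfrak v\cap\mathfrak h_\tau)=\inv\tau.$$
Both assertions follow from the long exact sequences.
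\end{proof}

By Fitting's lemma, each $\xi\in E$ has a nilpotent part, of some type $\bm$, and an invertible part, of some dimension $k\delta$. The invertible part is classified by the conjugacy class of the restriction $g\in GL_k$ of $\xi^l$ to degree $0$. This partitions $E$ into smooth irreducible locally closed sets
\begin{equation}\label{pieces}
O_{\bm,k}\cong G\times^{G_{\gamma-k\delta}\times GL_k}(O_{\bm,0}\times GL_k),
\end{equation}
where $O_{\bm,0}$ is the orbit of $\xi_\bm$.

Let $U=U_{\bm,k}$ be a dense open subset of $O_{\bm,k}$ on which $g$ has distinct eigenvalues and the nilpotent part has an algebraically varying Jordan basis. Such a set exists because a Jordan basis exists over the function field. We may shrink $U$ freely. Ordering the eigenvalues gives an irreducible $\mathfrak S_k$-cover of $U$, through which we regard $F\mathfrak S_k$-modules as local systems. Let $U_\beta\to U$ be the finite cover with monodromy $M^\beta$.

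\begin{lemma}\label{local}
\begin{enumerate}
\item If $\sum a_j=\gamma-k\delta$ and $|\beta|=k$, then $D(\ba+\beta\delta)-\dim O_{\bm,k}=D(\ba)-D(\ba(\bm))$.
\item Over $U$ we have $p_\ba^{-1}(U)\cong\bigsqcup_{|\beta|=k}\sF^\bm_{\ba-\beta\delta}\times U_\beta$. Hence $\sL_\ba|_U\cong\bigoplus_\beta H^*(\sF^\bm_{\ba-\beta\delta})\otimes M^\beta[D(\ba)]$.
\item A direct summand of $\sL_\ba$ which is nonzero on $O_{\bm,k}$ is nonzero at every point of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fibre $\sF^\bm_{\ba(\bm)}$ is a single point, the flag of kernels of the powers of $\xi_\bm$. The open subset of $\tF_{\ba(\bm)}$ on which all the maps $V_{j+1}/V_j\to V_j/V_{j-1}$ are injective maps bijectively onto $O_{\bm,0}$. Hence $D(\ba(\bm))=\dim O_{\bm,0}$. Next,
$$D(\ba)-\dim G_{\sum a_j}=\sum_{j\prec j'}\sum_ia_j^{i+1}a_{j'}^i-\sum_{j\le j'}\sum_ia_j^ia_{j'}^i$$
is unchanged when $\delta$ is added to $a_j$ for an odd letter $j$. Now apply \eqref{pieces}.

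(2) A $\xi$-stable flag is the direct sum of its intersections with the two Fitting summands. The invertible summand contributes nothing to the even steps, and its stable graded flags correspond to the $g$-stable flags in $\mathbb C^k$.

(3) The slice $\{\xi_\bm\}\times GL_k$ meets every $G$-orbit in $O_{\bm,k}$. By the argument for (2), the restriction of $\sL_\ba$ to the slice is a sum of shifts of direct images from the varieties of pairs $(g,\text{a $g$-stable flag of type }\beta)$. These varieties are smooth, and their maps to $GL_k$ are small \cite{BM}. So the direct images are the intersection complexes of the $M^\beta$. By the Krull--Schmidt theorem, a nonzero summand is nonzero at all regular semisimple points. Finally, the cohomology sheaves of a summand of $\sL_\ba$ are locally constant along $G$-orbits.
\end{proof}

\section{Indecomposable summands and the matrix $P$}

We use the identification \cite[\S8.6]{CG}
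\begin{equation}\label{Ext}
\bigoplus_j\Hom(\sL_{\mathbf b}|_\Omega,\sL_\ba|_\Omega[j])\cong H_*^{BM}\big((\tF_\ba\times_E\tF_{\mathbf b})|_\Omega\big).
\end{equation}
It holds for every analytic open set $\Omega\subseteq E$, and is compatible with restriction and with convolution.

\begin{theorem}\label{summands}
For $\si=(\bm,\eta)\in\Sigma$ and $k=|\eta|$, the complex $\sL_{\ba(\si)}$ has an indecomposable summand $\sE_\si$ with support $\overline O_{\bm,k}$ whose restriction to $U_{\bm,k}$ is $Y^\eta[\dim O_{\bm,k}]$. It is self-dual, and its endomorphism ring has residue field $F$. Every indecomposable summand of an $\sL_\ba$ with $|\ba|\in\Lambda(N|N,r)$ is a shift of exactly one $\sE_\si$.
\end{theorem}
\begin{proof}
Fix $(\bm,k)$, and put $\sK=\bigoplus_{|\beta|=k}\sL_{\ba(\bm)+\beta\delta}$. By Lemma \ref{local}(1),(2), the irreducible variety $\tF_{\ba(\bm)+\beta\delta}$ has dimension $\dim O_{\bm,k}$, and the preimage of $U$ in it is $U_\beta$. So $\sK$ has support $\overline O_{\bm,k}$, and $\sK|_U=\bigoplus M^\beta[\dim O_{\bm,k}]$. Choose a Zariski open $\Omega\subseteq E$ with $\Omega\cap\overline O_{\bm,k}=U$, and a point $\xi\in U$.

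\emph{Claim. Every morphism over $\Omega$ between $\sK$ and a shift of $\sL_\ba$, in either direction, induces the same map on stalks at $\xi$ as some morphism over $E$.}

By \eqref{Ext} and Lemma \ref{local}(2), such a morphism is a Borel--Moore class on a disjoint union of products $\sF^\bm_{\ba'}\times C$, where $C$ is a connected finite cover of $U$. Decompose the class using
$$H^{BM}_*(\sF^\bm_{\ba'}\times C)=H_*(\sF^\bm_{\ba'})\otimes H^*(C).$$
The terms involving $H^{>0}(C)$ restrict to zero over a small ball in $U$ around $\xi$, so they vanish on stalks. By Proposition \ref{paving}, the terms involving $H^0(C)$ are combinations of classes of algebraic subvarieties. These extend over $E$ by taking closures. This proves the claim.

In particular, the map $\End(\sK)\to\End_{\mathfrak S_k}(\bigoplus M^\beta)$ of finite dimensional algebras is onto. So restriction to $U$ is a bijection from the isomorphism classes of indecomposable summands of $\sK$ which are nonzero on $U$ to the Young modules. It preserves the residue fields of endomorphism rings. Let $\sE_\si$ correspond to $Y^\eta$. It occurs in $\sL_{\ba(\si)}$ because $K_{\eta\eta}=1$, and it is self-dual because $\sK$ and $Y^\eta$ are.

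Now let $\sE$ be an indecomposable summand of $\sL_\ba$. By Lemma \ref{local}(3), its support is a union of sets $\overline O_{\bm,k}$. Choose one which is an irreducible component. Shrink $U$ and $\Omega$ so that the support meets $\Omega$ exactly in $U$. By Lemma \ref{local}(2), $\sE|_U$ is a nonzero sum of shifted Young modules. Hence, for some $j$, there are morphisms $\sK\to\sE[j]\to\sK$ over $\Omega$ whose composite is a nonzero idempotent.

By the claim, there are morphisms $f:\sK\to\sE[j]$ and $f':\sE[j]\to\sK$ over $E$ with the same effect on stalks at $\xi$. Then $f'f$ is not nilpotent, and so neither is $ff'$. As $\End(\sE)$ is local, $ff'$ is invertible. Thus $\sE[j]$ is a summand of $\sK$ which is nonzero on $U$, and so is one of the $\sE_\si$. Different $\si$ are distinguished by supports and local systems.
\end{proof}

Let $[\sL_\ba:\sE_\si[j]]$ denote the multiplicity as a direct summand, and put
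$$C_\si=\sum_{\ba,j}[\sL_\ba:\sE_\si[j]]\,v^j\,\sx^\ba.$$
By self-duality, $C_\si$ is invariant under $v\mapsto v^{-1}$. For $\si=(\bm,\eta)$, $k=|\eta|$ and $\si'\in\Sigma$, define
\begin{equation}\label{P}
P_{\si\si'}=\sum_j\big[\mathcal H^j(\sE_{\si'})|_{U_{\bm,k}}:Y^\eta\big]\,v^{-j-\dim O_{\bm,k}}\in\mathbb N[v^{\pm1}].
\end{equation}
We put $P_{\si\si'}=0$ if the dimension vectors differ. The $\sE_\si$ do not depend on $N$, and they are defined over the prime field of $F$. So the matrix $P$ depends only on $r$, $l$ and $\operatorname{char}F$.

\begin{corollary}\label{APC}
We have $A_\si=\sum_{\si'}P_{\si\si'}C_{\si'}$. Here $P_{\si\si}=1$, and for $\si'\ne\si$ we have $P_{\si\si'}=0$ unless $\wt\si'<\wt\si$. Lemma \ref{top} also holds for $C_\si$.
\end{corollary}
\begin{proof}
Apply the right side of \eqref{P} to $\sL_\ba$ in place of $\sE_{\si'}$. By Lemma \ref{local}(1),(2) and Proposition \ref{paving}, the result is the coefficient of $\sx^\ba$ in $A_\si$. Decomposing $\sL_\ba$ by Theorem \ref{summands} gives the identity. All coefficients in it are nonnegative, $P_{\si\si}=1$, and $\sx^{\ba(\si')}$ occurs in $C_{\si'}$. The remaining assertions therefore follow from Lemma \ref{top}.
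\end{proof}

In characteristic $0$ the geometry can be removed from the answer, as in Nakajima's algorithm for $q,t$-characters \cite{N}. Let $A_{\si\si'}$ and $C_{\si\si'}$ be the coefficients of $\sx^{\ba(\si')}$ in $A_\si$ and $C_\si$.

\begin{proposition}\label{recursion}
Suppose $\operatorname{char}F=0$. Then $P$ is determined by \eqref{standard} through the following recursion. For $\wt\si'<\wt\si$, write
$$A_{\si\si'}-\sum_{\wt\si'<\wt\rho<\wt\si}P_{\si\rho}C_{\rho\si'}$$
as the sum of an element of $v\mathbb Z[v]$ and an element invariant under $v\mapsto v^{-1}$. These two elements are $P_{\si\si'}$ and $C_{\si\si'}$, respectively.
\end{proposition}
\begin{proof}
By Corollary \ref{APC}, the displayed expression equals $P_{\si\si'}+C_{\si\si'}$. By the decomposition theorem, $\sE_{\si'}$ is an intersection complex. Its support condition gives $P_{\si\si'}\in v\mathbb N[v]$ for $\si\ne\si'$. A decomposition of a Laurent polynomial of the stated kind is unique.
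\end{proof}

\section{A polynomial representation}

Let $R=\sZ[X_1,\ldots,X_r]$, with $w(X_a)=X_{w(a)}$, and let $R_\la=R^{W_\la}$. Put $Q_{ab}=X_a-tX_b-1$ and $\partial_j=(X_j-X_{j+1})^{-1}(1-s_j)$. The algebra $\sH$ acts on $R$ by $T_j=-1+Q_{j,j+1}\partial_j$. This is the usual polynomial representation of the affine Hecke algebra, whose standard variables are the $1+(t-1)X_a$. For $f\in R$,
\begin{equation}\label{cross}
T_jf=s_j(f)T_j-(1+(t-1)X_{j+1})\partial_j(f).
\end{equation}
The same relation holds in $\sH$ with $J_a$ in place of $X_a$. By induction on length,
\begin{equation}\label{Tw}
T_w=w\circ\rho_w+\sum_{w'<w}w'\circ(\text{rational function}),\qquad\rho_w=\prod_{\substack{a<b\\ w(a)>w(b)}}\frac{Q_{ba}}{X_a-X_b}.
\end{equation}

Let $c_\la(a)$ be the letter indexing the block of $\la$ which contains $a$. In the following products, $a<b$ run over the pairs in a common block of the indicated kind:
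$$\theta_\la=\prod_{\rm even}Q_{ab},\qquad\kappa_\la=\frac{\prod_{\rm odd}(-t^{-1}Q_{ba})}{\prod_{\rm all}(X_a-X_b)},\qquad\nabla_\la(f)=\sum_{w\in W_\la}w(\kappa_\la f).$$
Then $\nabla_\la$ maps $R$ to $R_\la$. Macdonald's identity \cite[III(1.4)]{Mac}, in the variables $1+(t-1)X_a$, says that
\begin{equation}\label{Mac}
\nabla_\la(\theta_\la)=\pi_\la.
\end{equation}

\begin{lemma}\label{action}
We have $z_\la=\theta_\la\nabla_\la$ on $R$. If $\phi\in1_\la\sS1_\mu$ and $\phi(z_\mu)=z_\la h$, then there is a unique $R^W$-linear map $\tilde\phi:R_\mu\to R_\la$ with $\tilde\phi\nabla_\mu=\nabla_\la h$. These maps define an action of $\sS$ on $\bigoplus R_\la$, and $\tilde\phi^d_{\la\mu}=\pi_\nu^{-1}\nabla_\la T_d\theta_\mu$.
\end{lemma}
\begin{proof}
For the first assertion we may assume that there is one block. If it is even, then $z_\la$ is a left multiple of each $T_j+1$, so $z_\la s_j=-z_\la$. If it is odd, then $z_\la$ is a right multiple of each $t-T_j=-\partial_j\circ Q_{j+1,j}$, so $s_jz_\la=z_\la$. The operator $\theta_\la\nabla_\la$ has the same symmetry. By \eqref{Tw}, it also has the same coefficient of the longest element. So the two are equal.

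Over $\mathbb Q(\upsilon)$ the map $\nabla_\mu$ is onto, by \eqref{Mac}, and $\tilde\phi=\pi_\mu^{-1}\nabla_\la h\theta_\mu$ is the unique solution. Uniqueness gives multiplicativity and the last formula. By (S1), $\phi(z_\mu)=h'z_\mu$ for some $h'\in\sH$. Thus $\theta_\la\tilde\phi=h'\theta_\mu$ maps $R_\mu$ into $R$. Since $\theta_\la$ has constant term $\pm1$, Gauss's lemma shows that $\tilde\phi(R_\mu)\subseteq R_\la$.
\end{proof}

After inverting the discriminant, $R$ is Galois over $R^W$. So an $R^W$-linear map $b:R_\mu\to R_\la$ has a unique expression $b(f)=\sum_ww(b_wf)$, where $w$ runs over the shortest representatives of $W/W_\mu$ and $b_w$ lies in the localisation. This expression is compatible with base change. Since $b$ takes $W_\la$-invariant values, it is determined by the $b_d$ with $d\in\sD_{\la\mu}$. Refine the Bruhat order on $\sD_{\la\mu}$ to a total order. We say that $b$ has \emph{order} at most $d$ if $b_{d'}=0$ for all $d'>d$.

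Fix $d\in\sD_{\la\mu}$, and put $c=c_\la\circ d$ and $c'=c_\mu$. The fibres of $(c,c')$ are intervals, which we call \emph{boxes}. They are the blocks of $W_\nu=d^{-1}W_\la d\cap W_\mu$. A box is \emph{mixed} if its two letters have different parities, and \emph{pure} otherwise. Define, with $(a,b)$ running over ordered pairs of distinct indices,
$$\varepsilon_d=\prod_{c(b)\prec c(a),\ c'(b)\not\prec c'(a)}Q_{ba}\ \Big/\prod_{c(b)\le c(a),\ c'(b)>c'(a)}(X_b-X_a).$$
This is $W_\nu$-invariant. Let $\bar\nu\in\Lambda(N|N,r)$ be the refinement of $\mu$ whose nonzero blocks are the pure boxes and the single elements of the mixed boxes, with parities inherited from $\mu$. Then $d\in\sD^\circ_{\la\bar\nu}$ and $1\in\sD^\circ_{\bar\nu\mu}$. Let $\partial:R_{\bar\nu}\to R^{W_\nu}$ be the product of the divided difference operators of the longest elements of the mixed boxes. It is surjective.

\begin{lemma}\label{leadalg}
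For $g\in R_{\bar\nu}$, the operator
$$\tilde\phi^d_{\la\bar\nu}\circ g\circ\tilde\phi^1_{\bar\nu\mu}=\pi_{\bar\nu}^{-1}\nabla_\la T_dg\theta_\mu$$
has order at most $d$. Its coefficient at $d$ is $\varepsilon_d\partial(g)$, up to a unit of $\sZ$ which is independent of $g$.
\end{lemma}
\begin{proof}
The equality follows from Lemma \ref{action} and $z_{\bar\nu}z_\mu=\pi_{\bar\nu}z_\mu$. In the expansion \eqref{Tw} of $T_d$, the terms with $w'<d$ contribute only to smaller double cosets. For $w\in W_\la$, we have $wd\in dW_\mu$ exactly when $d^{-1}wd\in W_\nu$. So the coefficient at $d$ is
$$\pi_{\bar\nu}^{-1}\sum_{w\in W_\nu}w(g\Theta),\qquad\Theta=d^{-1}(\kappa_\la)\,\rho_d\,\theta_\mu.$$
Now $d$ is increasing on the fibres of $c$ and on those of $c'$. Hence, up to a unit, the numerator of $\Theta$ is the product of the $Q_{ba}$ over the pairs of the following three kinds:
\begin{itemize}
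\item $a<b$, and $c(a)=c(b)$ is an odd letter;
\item $a<b$ and $c(b)<c(a)$;
\item $b<a$, and $c'(a)=c'(b)$ is an even letter.
\end{itemize}
The denominator is the product of the $X_b-X_a$ with $a<b$ and $c(b)\le c(a)$. The factors which involve two different boxes, together with the $Q_{ba}$ inside mixed boxes, make up $\varepsilon_d$. What remains is $\kappa_{\bar\nu}\theta_{\bar\nu}$ divided by the Vandermonde determinants of the mixed boxes. Summing over $W_\nu$ and using \eqref{Mac} gives the result.
\end{proof}

If $d\in\sD^\circ_{\la\mu}$, the case $g=1$ shows that $\tilde\phi^d_{\la\mu}$ has order $d$, with coefficient $\varepsilon_d$ up to a unit.

\section{The convolution algebra}

Complete $R\otimes_\sZ F$ at the points $([i_1],\ldots,[i_r])$, $\mathbf i\in I^r$. The result is
$$\hR=\prod_{\mathbf i\in I^r}F[[\zeta_1,\ldots,\zeta_r]],\qquad X_a=[i_a]+t^{i_a}\zeta_a\ \text{ on the factor }\mathbf i.$$
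On this factor we have
\begin{equation}\label{units}
\begin{aligned}
Q_{ba}&=t^{i_b}(\zeta_b-\zeta_a)&&\text{if }i_b=i_a+1,\\
X_b-X_a&=t^{i_b}(\zeta_b-\zeta_a)&&\text{if }i_b=i_a,
\end{aligned}
\end{equation}
and in all other cases these elements are units. Put $\hR_\la=\hR^{W_\la}=\hR^W\otimes_{R^W}R_\la$. The operators of \S6 extend to these rings by base change.

The $W_\la$-orbits on $I^r$ correspond to the refined weights $\ba$ with $|\ba|=\la$. Taking the $\zeta_a$ as Chern roots identifies $\hR_\la$ with the completion of $\bigoplus_{|\ba|=\la}H^*_G(\tF_\ba)$. On this space acts the completion $\hB$, along $H_G^{>0}(\mathrm{pt})$, of the convolution algebra
$$B=\bigoplus_{|\gamma|=r}\ \bigoplus_{\ba,\mathbf b}H_*^{BM,G_\gamma}(\tF_\ba\times_{E_\gamma}\tF_{\mathbf b}).$$
Let $1_\ba$ be the class of the diagonal of $\tF_\ba$, and put $1_\la=\sum_{|\ba|=\la}1_\ba$.

\begin{lemma}\label{leadgeo}
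The action of $\hB$ on $\bigoplus\hR_\la$ is faithful. For $d\in\sD_{\la\mu}$, the coefficients at $d$ of the elements of $1_\la\hB1_\mu$ of order at most $d$ form the set $\varepsilon_d\hR^{W_\nu}$.
\end{lemma}
\begin{proof}
Let $Z_d$ be the part of $\bigsqcup_{|\ba|=\la,|\mathbf b|=\mu}\tF_\ba\times_E\tF_{\mathbf b}$ where the underlying ungraded flags have relative position $d$. The union $Z_{\le d}$ is closed. Two graded flags have a common adapted homogeneous basis. So the components of $Z_d$ are vector bundles over $G$-orbits of pairs of flags, and are indexed by the dimension vectors of the boxes. Each orbit is an affine bundle over a partial flag variety. Hence the equivariant homology of $Z_d$ is even and free over $H_G^*(\mathrm{pt})$, and its completion is $\hR^{W_\nu}$. The long exact sequences break up, and $1_\la\hB1_\mu$ is filtered with these quotients.

Take a class on $Z_{\le d}$ which restricts to $g\in\hR^{W_\nu}$ on $Z_d$. We compute its action by localisation. Since $l\ge2$, a maximal torus of $G$ has no zero weight on $E$. Its fixed points are therefore isolated: they have $\xi=0$ and coordinate flags. Only the fixed points in $Z_{\le d}$ contribute, so the operator has order at most $d$. Its coefficient at $d$ is
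$$g\cdot\frac{\mathrm{eu}(T\tF_\ba)}{\mathrm{eu}(TZ_d)}=g\cdot\frac{\mathrm{eu}(\mathfrak h/\mathfrak h\cap\mathfrak h')}{\mathrm{eu}(\mathfrak p/\mathfrak p\cap\mathfrak p')}.$$
Here $\mathfrak p,\mathfrak p'\subseteq\operatorname{Lie}G$ are the stabilisers of the two flags, and $\mathfrak h,\mathfrak h'\subseteq E$ are the fibres of $\tF_\ba,\tF_{\mathbf b}$ over them.

Number the adapted basis so that the vector $a$ has degree $i_a$ and lies in the steps $c(a)$ and $c'(a)$. The matrix unit $a\mapsto b$ has weight $\zeta_b-\zeta_a$. It lies in $\mathfrak h$ if $i_b=i_a+1$ and $c(b)\prec c(a)$, and in $\mathfrak p$ if $i_b=i_a$ and $c(b)\le c(a)$. The same holds for $\mathfrak h'$ and $\mathfrak p'$ with $c'$. By \eqref{units}, the ratio of Euler classes is $\varepsilon_d$ times a unit of $\hR^{W_\nu}$. It is not a zero divisor, and both assertions follow.
\end{proof}

\begin{theorem}\label{retract}
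There are algebra homomorphisms $\iota:\sS_F\to\hB$ and $\mathrm{ev}:\hB\to\sS_F$ which preserve each $1_\la$ and satisfy $\mathrm{ev}\circ\iota=\mathrm{id}$. For $f\in R_\la$, multiplication by $f$ lies in $1_\la\hB1_\la$, and $\mathrm{ev}(f)=f^J$.
\end{theorem}
\begin{proof}
An operator of order at most $1$ is determined by its coefficient at $1$. So Lemmas \ref{leadalg} and \ref{leadgeo} show that $\hB$ contains the $\tilde\phi^1_{\la\mu}$ and multiplication by $\hR_\la$. By (S2), it contains every $\tilde\phi$. This defines $\iota$.

By the same two lemmas and induction on the order, $1_\la\hB1_\mu$ is spanned by the operators $\tilde\phi^d_{\la\bar\nu}\,g\,\tilde\phi^1_{\bar\nu\mu}$ with $g\in\hR_{\bar\nu}$. In particular, $\hB$ is generated by $\iota(\sS_F)$ and the rings $\hR_\la$.

Let $\omega=(1^r,0,\ldots,0|0,\ldots,0)$. Taking $\mu=\omega$ gives
$$\mathbf H:=1_\omega\hB1_\omega=\bigoplus_{w\in W}T_w\hR,\qquad1_\la\hB1_\omega=\bigoplus_{d\in\sD_{\la\omega}}\nabla_\la T_d\hR.$$
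Multiplication by $\theta_\la$ identifies the second space with $z_\la\mathbf H=z_\la\sH_F\otimes_{\sH_F}\mathbf H$. By \eqref{cross}, and since the eigenvalues of the $J_a$ are among the $[i]$, the rule $T_wf\mapsto T_wf(J_1,\ldots,J_r)$ is a homomorphism $\mathbf H\to\sH_F$. Hence $\hB$ acts by $\sH_F$-endomorphisms on
$$\hB1_\omega\otimes_{\mathbf H}\sH_F=\bigoplus_\la z_\la\sH_F.$$
Call this action $\mathrm{ev}$. The relation $\tilde\phi\nabla_\mu=\nabla_\la h$ gives $\mathrm{ev}(\tilde\phi)=\phi$. The relation $f\nabla_\la=\nabla_\la f$ gives $\mathrm{ev}(f)=f^J$ for $f\in R_\la$. Finally, $\hR_\la$ has the same image as $R_\la\otimes F$. So all the generators of $\hB$ map into $\sS_F$.
\end{proof}

\begin{proposition}\label{Bsimple}
The irreducible $\hB$-modules are absolutely irreducible and are indexed by $\Sigma$. If $L_\si$ corresponds to $\si$, then $\sum_\ba\dim(1_\ba L_\si)\,\sx^\ba=C_\si|_{v=1}$.
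\end{proposition}
\begin{proof}
By Nakayama's lemma, $H_G^{>0}(\mathrm{pt})$ kills every irreducible module. By the freeness in the proof of Lemma \ref{leadgeo}, the quotient of $\hB$ by the ideal it generates is the non-equivariant convolution algebra. By \eqref{Ext}, this is the finite dimensional graded algebra $\operatorname{Ext}^*(\sL,\sL)$, where $\sL=\bigoplus\sL_\ba$.

The indecomposable projective modules of such an algebra are gradable, uniquely up to shift. They therefore correspond to the indecomposable summands of $\sL$ up to shift. By Theorem \ref{summands}, these are the $\sE_\si$, and the residue fields are $F$. So $\dim1_\ba L_\si$ is the total multiplicity of the shifts of $\sE_\si$ in $\sL_\ba$.
\end{proof}

\section{Irreducible $\sS_F(m|n,r)$-modules and their characters}

\begin{theorem}\label{main}
Let $F$ be any field, let $q^2\in F^\times$ have finite quantum characteristic $l$, and let $m,n,r$ be arbitrary. For each pair of partitions $(\mu,\eta)$ with $|\mu|+l|\eta|=r$, there is an $\sS_F(m|n,r)$-module $L_{m|n}(\mu,\eta)$ with the following properties.
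\begin{enumerate}
\item With $P$ as in \eqref{P}, $x=(x_1,\ldots,x_m)$ and $y=(y_1,\ldots,y_n)$,
$$\ch L_{m|n}(\mu,\eta)=\sum_{(\bm,\eta')\in\Sigma}(P^{-1})_{(\bm(\mu),\eta),(\bm,\eta')}(1)\;e_\bm(x|y)\,\chi_{\eta'}(y_1^l,\ldots,y_n^l).$$
\item The nonzero $L_{m|n}(\mu,\eta)$ are absolutely irreducible and pairwise non-isomorphic, and every irreducible module is one of them.
\item If $m,n\ge r$, then $L_{m|n}(\mu,\eta)$ is nonzero and has highest weight $(\mu|l\eta)$.
\end{enumerate}
If $\operatorname{char}F=0$, then $\chi_{\eta'}=s_{\eta'}$ and $P$ is given by Proposition \ref{recursion}.
\end{theorem}
\begin{proof}
First take $m=n=N$. Let $L$ be an irreducible $\sS_F$-module. Inflated through $\mathrm{ev}$, it becomes some $L_\si$, say with $\si=(\bm,\eta)$. By Corollary \ref{APC} and Proposition \ref{Bsimple}, its highest weight is $\la=\wt\si=(\mu|l\eta)$, and $1_\la L=1_{\ba(\si)}L$ has dimension $1$. So $f\in R_\la$ acts on $1_\la L$ by its value on the $W_\la$-orbit of points corresponding to $\ba(\si)$.

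On the other hand, $f$ acts as $f^J$, by Theorem \ref{retract}. Invariant polynomials separate orbits. Lemma \ref{JM} therefore shows that, for each $j\le N$, the $j$th term of $\ba(\bm)$ lists the residues in row $j$ of $\mu$. Thus $\ba(\bm)=\ba(\bm(\mu))$, and so $\bm=\bm(\mu)$.

Conversely, given $(\mu,\eta)$, restrict $L_{(\bm(\mu),\eta)}$ to $\sS_F$ through $\iota$. The restriction has highest weight $(\mu|l\eta)$, and hence so does one of its composition factors. By the preceding argument, this factor inflates to $L_{(\bm(\mu),\eta)}$.

The irreducible $\sS_F$-modules are therefore exactly the $L_{(\bm(\mu),\eta)}$. Their characters are found by putting $v=1$ in $C=P^{-1}A$ and forgetting residues, as at the end of \S3.

For general $m,n$, put $L_{m|n}(\mu,\eta)=eL_{(\bm(\mu),\eta)}$, with $e$ as in \S2. The nonzero truncations of the irreducible $\sS_F$-modules form a complete irredundant list of the irreducible $e\sS_Fe$-modules. On characters, truncation sets the extra variables to $0$.
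\end{proof}

Suppose $l\ge3$. The irreducible modules of an endomorphism algebra correspond to the indecomposable summands of the module, and weight multiplicities correspond to multiplicities of summands. This gives the following.

\begin{corollary}
If $l\ge3$, the indecomposable summands of the signed $q$-permutation modules of $\sH_F$ are indexed by the pairs $(\mu,\eta)$. The multiplicity of the summand indexed by $(\mu,\eta)$ in $z_\la\sH_F$ is the coefficient of $x^{\la^{(0)}}y^{\la^{(1)}}$ in Theorem \ref{main}(1). For $q=1$, these are the signed $p$-Kostka numbers.
\end{corollary}

The set $O_{\emptyset,k}$ is open in $E_{k\delta}$. Hence $P_{(\emptyset,\eta),\si'}=0$ for $\si'\ne(\emptyset,\eta)$, and
\begin{equation}\label{frob}
\ch L_{m|n}(\emptyset,\eta)=\chi_\eta(y_1^l,\ldots,y_n^l).
\end{equation}

For the last result, let $m,n\ge1$ and $\operatorname{char}F\ne2$. Let $L(\la)$ be the finite dimensional irreducible supermodule with dominant highest weight $\la\in\mathbb Z^{m+n}$. We take it over the quantum hyperalgebra of $\mathfrak{gl}_{m|n}$ as in \cite{DLZ} or, when $q=1$, over the supergroup $GL(m|n)$. By \cite[\S\S6--7]{DLZ} and \cite[Th.~6.5]{BK}, $L(\la)$ is an $\sS_F(m|n,|\la|)$-module if and only if $\la\in\mathbb N^{m+n}$ and $j_l(\la^{(1)})\le\la_m$. Here $j_l$ is a combinatorial function whose value is at most $n$.

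\begin{corollary}\label{supergroup}
Let $\kappa=(1^m|(l-1)^n)$, and choose $s\ge0$ with $\la_m+s\ge n$ and $\la_{m+n}+s\ge0$. Then $\ch L(\la)$ is $\big(\prod_ix_i\prod_jy_j^{l-1}\big)^{-s}$ times the unique character in Theorem \ref{main}(1) with highest weight $\la+s\kappa$.
\end{corollary}
\begin{proof}
The Berezinian has weight $(1^m|(-1)^n)$. By \eqref{frob} with $\eta=(1^n)$, there is a one dimensional module of weight $(0^m|l^n)$. Their tensor product has weight $\kappa$. Tensoring with it $s$ times takes $L(\la)$ to $L(\la+s\kappa)$, which is a module for a $q$-Schur superalgebra by the criterion above.
\end{proof}

\begin{remarks}
(1) Let $r=l$ and $\gamma=\delta$, so that $E=\mathbb C^l$. The labels $\si$ correspond to the subsets $J$ of the arrows, with the full set corresponding to $(\emptyset,(1))$. The $\sE_\si$ are shifted constant sheaves on coordinate subspaces. So $P_{JJ'}=v^{|J'|-|J|}$ for $J\subseteq J'$, and $P_{JJ'}=0$ otherwise. For $l=3$ we obtain
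$$\ch L_{m|n}((2,1),\emptyset)=e_2e_1-2e_3+\sum_jy_j^3.$$
For $m,n\ge1$ this is not supersymmetric. Thus, even for restricted $\mu$, one cannot obtain the character by substituting hook Schur functions into the character of the corresponding $q$-Schur algebra module.

(2) If $n=0$, only the terms with $\eta'=\emptyset$ survive. These involve only nilpotent orbits, as in \cite{VV}.

(3) In positive characteristic we have no combinatorial recursion for $P$, and the characters do differ from those in characteristic $0$. For example, \eqref{frob} with $\eta=(p)$ gives $\sum_jy_j^{pl}$, which is not $s_{(p)}(y_1^l,\ldots,y_n^l)$ when $n\ge2$. For $q=1$ and $n=0$, the problem already contains that of the decomposition numbers of the symmetric groups.
\end{remarks}

\end{document}
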